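\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Uniform Bogomolov and Mordell--Lang in characteristic $p$]
{The uniform Bogomolov and Mordell--Lang conjectures\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and $K$ an
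algebraic closure of the function field of a curve over $k$. Let $A$ be an
abelian variety over $K$ with a symmetric ample line bundle $L$, and write
$\|x\|^2$ for the N\'eron--Tate height of $x\in A(K)$. Subvarieties are closed
and integral. For a subvariety $X$ of $A$ and $P\in A(K)$, put
\begin{align*}
R_X(P)&=\inf\bigl\{R\ge0 \bigm| \{x\in X(K)\mid \|x-P\|\le R\}
\text{ is dense in }X\bigr\},\\
R(X)&=\inf_{P\in A(K)}R_X(P).
\end{align*}
For algebraically closed fields $E_0\subset E$, a subvariety $X$ of an abelian
variety $A$ over $E$ is called \emph{$E_0$-special} if
\[ X=a+G+\varphi(Y_E), \]
where $a$ is a point, $G$ is an abelian subvariety, $Y$ is a subvariety of an
abelian variety $B$ over $E_0$, and $\varphi:B_E\to A$ is a homomorphism. The
\emph{rank} of an abelian group $\Gamma$ is $\dim\Gamma\otimes\mathbb{Q}$.

The two statements below are the characteristic $p$ counterparts of theorems
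of Dimitrov--Gao--Habegger \cite{DGH}, K\"uhne \cite{Ku} and Gao--Ge--K\"uhne
\cite{GGK}. In both, $c$ and $\epsilon$ are positive numbers depending only on
$\dim A$ and $\deg_LX$.

\begin{conj}[Uniform Bogomolov conjecture]\label{conjB}
If $X$ is not $k$-special, then $R(X)>0$, and the points of $X$ in any ball of
radius $\epsilon R(X)$ lie on at most $c$ proper subvarieties of $X$ of degree
at most $c$.
\end{conj}

\begin{conj}[Uniform Mordell--Lang conjecture]\label{conjML}
The points of $X$ in a subgroup of rank $r$ lie on at most $c^{1+r}$
$\Fp$-special subvarieties of $X$.
\end{conj}

The following is known in these directions.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item For curves in their Jacobians in characteristic $0$, explicit lower
bounds for $R(X)$ were given by Yamaki \cite{Ya1} in the hyperelliptic case,
after work of Moriwaki, and by Zhang \cite{Zh} and Cinkir \cite{Ci} in general.
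For all non-special $X$, the inequality $R_X(P)>0$ was proved by
Cantat--Gao--Habegger--Xie \cite{CGHX} in characteristic $0$, and in general by
Xie--Yuan \cite{XY}, building on Gubler \cite{Gu} and Yamaki \cite{Ya2}.
\item Uniform bounds for small points on curves in their Jacobians, in any
characteristic, are due to Looper--Silverman--Wilms \cite{LSW} and Yuan
\cite{Yu}. Lin--Lu--Yap \cite{LLY} recently proved the Bogomolov conjecture
over globally valued fields and deduced a uniform height gap in all dimensions.
They bound the number of small points on curves, and state the expectation that
a uniform Bogomolov theorem holds in general.
\item Hrushovski \cite{Hr} proved Conjecture \ref{conjML} with ``finitely
many'' in place of $c^{1+r}$, for groups contained in the prime-to-$p$ division
hull of a finitely generated group. For other groups of finite rank, considered
by Abramovich--Voloch \cite{AV}, see \cite{GM} and \cite{Ro}.
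\item For curves and groups of separable points, under further hypotheses,
Buium--Voloch \cite{BV} and Pacheco--Pazuki \cite{PP} gave explicit bounds.
These bounds grow with $p$.
\end{enumerate}

We prove both conjectures, by way of a statement of ``Mordell--Lang plus
Bogomolov'' type. In characteristic $0$, statements of this type are due to
Poonen \cite{Po} and, uniformly, Ge \cite{Ge} over number fields, and to Liu
\cite{Li} over function fields.

\begin{thm}\label{main}
For all $g,d\ge1$ there are positive numbers $c=c(g,d)$ and
$\epsilon=\epsilon(g,d)$, independent of $p$ and $K$, with the following
property. Suppose that $\dim A\le g$, that $\deg_LX\le d$, and that $X$ is not
$k$-special. Then, for every subgroup $\Gamma\subset A(K)$ of finite rank $r$,
the set
\[ \Bigl\{x\in X(K)\Bigm| \inf_{\gamma\in\Gamma}\|x-\gamma\|\le\epsilon R(X)\Bigr\} \]
lies on at most $c^{1+r}$ proper subvarieties of $X$ of degree at most $c$.
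\end{thm}

Conjecture \ref{conjB} follows by taking $\Gamma=\mathbb{Z}P$; for $R(X)>0$ see
Remark \ref{positive}. The next theorem makes no reference to heights.

\begin{thm}\label{ML}
For all $g,d\ge1$ there is $c=c(g,d)$ with the following property. Let $F$ be an
algebraically closed field of any characteristic $p>0$, $A$ an abelian variety
over $F$ of dimension at most $g$, and $X$ a subvariety of degree at most $d$
with respect to an ample line bundle on $A$. If $\Gamma\subset A(F)$ is a
subgroup of finite rank $r$, then $X(F)\cap\Gamma$ lies on at most $c^{1+r}$
$\Fp$-special subvarieties of $X$ of degree at most $c$.
\end{thm}

\begin{cor}\label{curves}
\begin{enumerate}
\item If $A$ receives no nonzero homomorphism from an abelian variety defined
over $\Fp$, then $X(F)\cap\Gamma$ lies on at most $c(g,d)^{1+r}$ translates of
abelian subvarieties contained in $X$.
\item Let $C$ be a smooth projective curve of genus $g\ge2$ over $F$ which cannot
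be defined over $\Fp$. Under any Abel--Jacobi embedding, $C$ has at most
$c(g)^{1+r}$ points in a subgroup of rank $r$ of its Jacobian. In particular,
a non-isotrivial curve of genus $g\ge2$ over any global function field has at
most $c(g)^{1+r}$ rational points, where $r$ is its Mordell--Weil rank.
\end{enumerate}
\end{cor}

The proof argues by contradiction in an ultraproduct, so the constants are not
effective. This way of obtaining uniformity was suggested by Hrushovski and is
used in \cite{Hu} and \cite{LLY}. For small points we rely on the main theorem
of \cite{LLY}, recalled as Theorem \ref{LLY}. Most of our work concerns large
points. There the method of Vojta \cite{Vo} and Faltings \cite{Fa} meets an
obstacle, because the product theorem fails when the ratios of the heights are
close to powers of $p$. In exactly that case, Frobenius moves the points to
points of comparable height on twists of $X$, and Vojta's divisor becomes a real
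nef class of bounded size on a variety of bounded degree. We analyse this class
by means of the submodularity of numerical dimension (\cite{BH}; see also
\cite{HX}) and an argument with independent copies of a generic point, of a kind
familiar in model theory. It turns out that large points are Frobenius
conjugates of a single point to first order (Theorem \ref{large}). An induction
on sums of Frobenius orbits, suggested by the $F$-sets of Moosa--Scanlon
\cite{MS}, finishes the proof.

\section{Some remarks on heights over ultraproducts}

Theorem \ref{main} is insensitive to rescaling the height, so we may take
$K=\overline{k(t)}$ with its usual height $h$. The symbol $\sum_v$ denotes the
normalized sum over the places of a finite extension of $k(t)$ over which the
objects in question are defined.

Fix a nonprincipal ultrafilter on $\mathbb{N}$ and fields
$K_\nu=\overline{k_\nu(t)}$ as above, of characteristics $p_\nu$. Let $\Omega$ be
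their ultraproduct and ${}^*\R$ the ultrapower of $\R$. An object is
\emph{internal} if it is given by a sequence indexed by $\nu$. For
$a,b\in{}^*\R_{\ge0}$, we write $a=O(b)$ if $a\le Cb$ for some real $C$, and
$a\asymp b$ if also $b=O(a)$. We write $a=o(b)$, or $a\ll b$, if $a\le\eta b$ for
every real $\eta>0$. A number is \emph{finite} if it is $O(1)$ and
\emph{infinitesimal} if it is $o(1)$. The number $p=(p_\nu)$ may be finite or
infinite. An internal set of finite numbers has a real upper bound. An internal
condition which holds for all positive integers holds for some infinite one
(overspill).

Varieties and morphisms are over the algebraically closed field $\Omega$ unless
they are called internal. Spreading them out over a finitely generated subring
of $\Omega$ gives varieties and morphisms over almost all $K_\nu$, with the same
dimensions and intersection numbers. Conversely, subvarieties of $\PP^N$ of
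bounded degree form a bounded family over $\mathbb{Z}$, so an internal subvariety
of finite degree is a variety over $\Omega$.

Each abelian variety $B$ comes with an embedding by a symmetric very ample
bundle, denoted by $L$. On a product we use the Segre embedding. The group
$\Hom^*(B,B')$ of internal homomorphisms has internal rank at most
$4\dim B\dim B'$. An element $\varphi$ of it lies in $\Hom(B,B')$ if and only if
$CL-\varphi^*L$ is nef for some finite $C$, as one sees from the degree of its
graph. In that case $\|\varphi(x)\|=O(\|x\|)$, and $\|\varphi(x)\|\asymp\|x\|$ if
the kernel is finite. We freely use Chow's theorem that homomorphisms and abelian
subvarieties are defined over any algebraically closed field of definition of the
abelian varieties concerned.

Heights on $\Omega$ take values in ${}^*\R$. For $s\ge0$, the sets
\[ \Omega_{\le s}=\{a\in\Omega\mid h(a)=O(s)\},\qquad
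   \Omega_{<s}=\{a\in\Omega\mid h(a)=o(s)\} \]
are algebraically closed subfields. The field $\Omega_0=\Omega_{\le0}$ is the
ultraproduct of the $k_\nu$. For $Y\subset\PP^N$, let $h(Y)$ be the height of its
Chow form. Then $Y$ is defined over $\Omega_{\le s}$ (resp.\ $\Omega_{<s}$) if and
only if $h(Y)=O(s)$ (resp.\ $h(Y)=o(s)$).

Let $\mathcal{Q}$ be the internal group of integral powers of $p$. Each
$q\in\mathcal{Q}$ gives an automorphism $a\mapsto a^q$ of $\Omega$ which
multiplies heights by $q$. We denote its effect on points, varieties and
morphisms by a superscript $(q)$. For $q\ge1$, the map $x\mapsto x^{(q)}$ is an
internal isogeny
\[ \Fr_q:B\to B^{(q)},\qquad \Fr_q^*L=qL,\qquad \|x^{(q)}\|^2=q\|x\|^2 . \]

\begin{lem}\label{basic}
Let all the data below be defined over $\Omega_{\le s}$.
\begin{enumerate}
\item Consider the metrics on a line bundle over a projective variety given by two
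finite generating sets of sections. Their logarithms differ at $v$ by at most
$\delta_v$, where $\sum_v\delta_v=O(s)$. The same holds for the standard and the
canonical metric of $L$ on an abelian variety. In particular
$\bigl|\|x\|^2-h(x)\bigr|=O(s)$.
\item On a projective variety $Y$ there is an internal set of points of height
$O(s)$ which is dense in $Y_\nu$ for almost all $\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
Each section in one set is integral over the algebra generated by the other set,
and the finitely many coefficients of these integral equations have height
$O(s)$. This gives the first assertion. The second follows by applying it to
$[2]^*L\simeq4L$ and summing Tate's series. For (2), take the inverse image of
$\PP^{\dim Y}(\Omega_0)$ under a finite projection defined over $\Omega_{\le s}$.
\end{proof}

Next, let $E_0\subset E$ be any algebraically closed fields. Consider pairs
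$(A,X)$ of an abelian variety and a subvariety over $E$. Two pairs are
\emph{equivalent} if $\varphi(X')=nX+a$ for an isogeny $\varphi:A'\to A$, an
integer $n\ge1$ and a point $a$. A pair \emph{descends} to an algebraically closed
subfield if some equivalent pair is defined over it. We say that $A$ descends if
$(A,A)$ does.

Given $X\subset A$, let $G$ be the reduced identity component of its stabilizer.
Let $\bar X$ be a translate of $X/G\subset A/G$ through the origin, and $\bar A$
the abelian subvariety which it generates. Then
\begin{equation}\label{special}
X\text{ is $E_0$-special}\iff(\bar A,\bar X)\text{ descends to }E_0 .
\end{equation}
Indeed, suppose that $\bar X$ is a translate of $\varphi(Y_E)$. We may assume that
$Y$ contains $0$ and generates $B$, and, by Chow's theorem, that $\varphi$ has
finite kernel. Then $\varphi$ is an isogeny onto $\bar A$. For the converse, use
Poincar\'e's reducibility theorem and the fact that the components of
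$[n]^{-1}(n\bar X+a)$ are translates of $\bar X$.

\begin{lem}\label{minimal}
Among the algebraically closed fields between $E_0$ and $E$ to which a given pair
descends, there is a smallest one, and it has finite transcendence degree over
$E_0$. The same is true for the fields of definition of the translates of a given
subvariety of $B_E$, where $B$ is an abelian variety over $E_0$.
\end{lem}

\begin{proof}
We treat both cases together. Choose a representative of the class over a field
$E_1$ of least transcendence degree over $E_0$. Suppose that another
representative is defined over $E_2$, and that $\beta\in E_1\setminus E_2$. Spread
the first representative out over a finitely generated $E_0$-algebra
$\mathcal{R}\subset E_1$ containing $\beta$. Spread its equivalence with the second
one out over a finitely generated $E_2$-algebra $\mathcal{R}'\supset\mathcal{R}$ in
$E$. Since $\beta$ is transcendental over $E_2$, every dense open subset of
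$\operatorname{Spec}\mathcal{R}'$ has an $E_2$-point at which the value of $\beta$
lies in $E_0$. Specializing there gives a representative defined over a proper
quotient of $\mathcal{R}$. This contradicts the choice of $E_1$.
\end{proof}

The heights of the elements of a field of finite transcendence degree over
$\Omega_0$ are $O(s)$, where $s$ is the largest height in a transcendence basis.
Hence, if a pair over $\Omega$ does not descend to $\Omega_0$, there is $s>0$ such
that it descends to $\Omega_{\le s}$ but not to $\Omega_{<s}$.

\begin{cor}\label{twist}
If an abelian variety $B$ is isogenous to $B^{(q)}$ over $\Omega$ for an infinite
$q\in\mathcal{Q}$, then $B$ descends to $\Omega_0$.
\end{cor}

\begin{proof}
Otherwise take $s$ as above. Then $B$ is isogenous to $B^{(1/q)}$, which descends
to $\Omega_{\le s/q}\subset\Omega_{<s}$. This is a contradiction.
\end{proof}

\begin{thm}[{Lin--Lu--Yap \cite[Theorem 1.4]{LLY}}]\label{LLY}
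Let $E$ be a countable algebraically closed non-archimedean globally valued field,
and $E_0$ its subfield of elements of height zero. A subvariety of an abelian
variety over $E$ whose canonical height is zero is $E_0$-special.
\end{thm}

\begin{cor}\label{small}
Let $X\subset A$ be defined over $\Omega_{\le s}$, where $s>0$. If the points with
$\|x\|^2=o(s)$ are dense in $X$, then $X$ is $\Omega_{<s}$-special.
\end{cor}

\begin{proof}
The standard part of $h/s$ makes $\Omega_{\le s}$ a non-archimedean globally valued
field (see \cite[\S1.1]{LLY}), whose elements of height zero form $\Omega_{<s}$.
By Lemma \ref{basic}, the given points are rational over it and have canonical
height zero. Pass to a countable algebraically closed subfield over which $A$, $X$
and a dense set of these points are defined. The normalized canonical height of $X$
is nonnegative and at most the essential minimum \cite{CM}. So it is zero, and
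Theorem \ref{LLY} applies.
\end{proof}

\begin{rem}\label{positive}
It follows that $R(X)>0$ for every $X$ over $K$ which is not $k$-special. Suppose
that $R(X)=0$. We may assume that $X$ has finite stabilizer. Over the ultrapower of
$K$, some translate $X-P$ has a dense set of points of infinitesimal norm. These
are rational over $\Omega_{\le1}$, so $X-P$ is defined over $\Omega_{\le1}$ and $X$
is $\Omega_{<1}$-special. Since $K\cap\Omega_{<1}=k$, \eqref{special} and Lemma
\ref{minimal} show that $X$ is $k$-special.
\end{rem}

\section{The structure of large points}

\subsection{Definitions and terminology}\label{setting}

In this section we fix an internal integer $r\ge0$, a number $s_0>0$, and a
subvariety $X\subset A$ of positive dimension with finite stabilizer, where $A$ and
$X$ are defined over $\Omega_{\le s_0}$. Put $g=\dim A$. We assume that
$A=\prod_\alpha B_\alpha$ with each $B_\alpha$ simple, and that each factor which
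descends to $\Omega_0$ is defined over $\Omega_0$. Let $A_0$ be the product of the
latter factors. By \cite[Theorems 1 and 2]{Ab}, the translates of nonzero abelian
subvarieties contained in $X$ fill up a proper closed subset of $X$. We denote its
complement by $X^\circ$.

All index sets $J$ are internally finite, and all families indexed by them are
internal.

\begin{Def}
\begin{enumerate}
\item $J$ is \emph{large} if $(\#J)^{1/(1+r)}$ is infinite. To \emph{shrink} $J$ is
to replace it by a large subset.
\item A family of positive numbers $(t_j)_{j\in J}$ is \emph{spread} if $t_i\ll t_j$
or $t_j\ll t_i$ whenever $i\ne j$.
\item A family $(a_j)_{j\in J}$ in $A(\Omega)$ is \emph{thin} if there is an internal
subgroup $\Lambda$ of internal rank $O(1+r)$ such that every $a_j$ is at distance
$o(\sqrt{s_0})$ from $\Lambda$.
\end{enumerate}
\end{Def}

\begin{Def}
A \emph{Frobenius family} with \emph{exponents} $(q_j)$ is a family of subvarieties
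\[ Y_j=\varphi_j\bigl(Y^{(q_j)}\bigr)\subset A_0\qquad(j\in J). \]
Here $(q_j)$ is a spread family in $\mathcal{Q}$ with $q_j\ge1$, $B$ is an abelian
variety defined over $\Omega_0$, $Y\subset B$ is a subvariety over $\Omega$, and
$\varphi_j\in\Hom(B^{(q_j)},A_0)$.
\end{Def}

The $\varphi_j$ are defined over $\Omega_0$. If $Y$ is a point $\gamma$, the family
lies in $\Hom^*(B,A)\gamma$ and hence is thin. Sums and differences of thin
families are thin.

\begin{lem}\label{shrink}
Let $J$ be large. Each of the following can be achieved by shrinking $J$.
\begin{enumerate}
\item The members of a given family in $[0,\infty]$ are all finite or all infinite.
\item A given family of positive numbers is spread, or its members are all comparable
under $\asymp$. A given family in $\mathcal{Q}$ is spread or constant.
\item Given vectors $v_j$ of finite norm in an internal real space with a semidefinite
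inner product, all infinitesimally near one subspace of dimension $O(1+r)$, every
$\|v_i-v_j\|$ is infinitesimal.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), keep the lower half if the median is finite, and the upper half otherwise.
For (2), round to powers of $2$ in the first case. Either one value is taken
$(\#J)^{1/2}$ times, or there are at least $(\#J)^{1/2}$ values. In the latter case
keep one index for every $N$-th value, where $N=\lfloor(\#J)^{1/4}\rfloor$. For (3),
note that for $0<\eta<1$ a ball of finite radius in the subspace is covered by
$(C/\eta)^{C(1+r)}$ balls of radius $\eta$, with $C$ real. This number is at most
$(\#J)^{1/2}$ for some infinitesimal $\eta$.
\end{proof}

The next theorem takes the place of Vojta's inequality, and its proof occupies the
remainder of the section.

\begin{thm}\label{large}
Let $J$ be large and let $(z_j)_{j\in J}$ be a thin family in $X^\circ$.
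\begin{enumerate}
\item If $\|z_j\|^2\gg s_0$ for all $j$, then, after shrinking $J$, there are $H>0$
and $q_j\in\mathcal{Q}$ with $q_j\ge1$ and $\|z_j\|^2\asymp q_jH$.
\item Let $H>0$ and let $(q_j)$ be a spread family in $\mathcal{Q}$ such that
$q_j\ge1$, $q_jH\gg s_0$ and $\|z_j\|^2=O(q_jH)$. Then, after shrinking $J$, there is
a Frobenius family of points $(b_j)$ with exponents $(q_j)$ such that
$\|z_j-b_j\|^2=o(q_jH)$.
\end{enumerate}
\end{thm}

\subsection{Preliminaries to the proof of Theorem \ref{large}}

For the first two results, fix $H>0$ and internal positive integers
$w_1,\dots,w_m$ with $w_m=1$, such that
\begin{equation}\label{weights}
m=1,\qquad\text{or}\qquad w_1\gg w_2\gg\dots\gg w_m\ \text{ and }\ \log w_1\ll\log p .
\end{equation}
Put $E_i=\Omega_{<H/w_i}$. Given an internal integer $D\ge1$, a monomial
$z_1^{\alpha_1}\cdots z_m^{\alpha_m}$ in $m$ groups of variables has \emph{weight}
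$\sum_i|\alpha_i|/(Dw_i)$. The \emph{index} of a function at a point is the least
weight occurring in its Taylor expansion. The proof of the following lemma is that of
Faltings's product theorem \cite{Fa}; condition \eqref{weights} supplies the
separability which it requires.

\begin{lem}\label{roth}
Let $x_i\in\mathbb{A}^{n_i}(\Omega)$ be generic over $E_i$. Let $Q\ne0$ be an internal
polynomial of degree at most $Dw_i$ in the $i$-th group of variables, whose
coefficient vector has height $h(Q)=o(DH)$. Then the index of $Q$ at
$x=(x_1,\dots,x_m)$ is infinitesimal.
\end{lem}

\begin{proof}
Put $n=\sum n_i$, and suppose that the index exceeds $n\delta$ for a real $\delta>0$.
Let $T_\sigma$ be the internal closed set where the index exceeds $\sigma$. The $n+1$
proper closed sets $T_0\supset T_\delta\supset\dots\supset T_{n\delta}$ contain $x$.
Two consecutive ones, $T_\sigma$ and $T_{\sigma+\delta}$, have the same dimension at
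$x$, so they have a common component $W\ni x$. Let $b$ be its codimension. The Hasse
derivatives of $Q$ of weight at most $\sigma$ cut out $T_\sigma$, and have index
greater than $\delta$ along $W$. Let $\mu$ be the multiplicity along $W$ of the ideal
which they generate.

Let $\mathcal{C}$ be the curve of a field of definition, and $\mathcal{W}$ the closure
of $W$ in $\prod\PP^{n_i}\times\mathcal{C}$. Let $\xi_i$ be the hyperplane classes and
$\Phi$ the class of degree one on $\mathcal{C}$, intersection numbers being normalized
as heights are. The derivatives are global sections of a nef line bundle of class
$\mathcal{N}=\sum Dw_i\xi_i+h(Q)\Phi$. Blow up their ideal, with exceptional divisor
$\mathcal{E}$. Then $\mathcal{N}-\mathcal{E}$ is globally generated, and
$\mathcal{E}(\mathcal{N}-\mathcal{E})^{b-1}$ pushes forward to $\mu\mathcal{W}$ plus an
effective cycle. Since
\[ \mathcal{N}^b=(\mathcal{N}-\mathcal{E})^b+
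\mathcal{E}\sum_{a<b}\mathcal{N}^a(\mathcal{N}-\mathcal{E})^{b-1-a}, \]
we have $\mu\mathcal{W}\le\mathcal{N}^b$ against products of nef classes. Writing
$\deg_eW$ for the multidegrees of $W$, we obtain
\begin{align}
\mu\deg_eW&=O\Bigl(\prod(Dw_i)^{n_i-e_i}\Bigr)&&(|e|=\dim W),\label{bez1}\\
\mu\,(\mathcal{W}\cdot\xi^e)&=O\Bigl(h(Q)\prod(Dw_i)^{n_i-e_i}\Bigr)&&(|e|=\dim W+1).
\label{bez2}
\end{align}

Suppose that some of the coordinates, $e_i$ of them from the $i$-th group, form a
separating transcendence basis on $W$. Extend scalars from the field which they
generate to its algebraic closure. By separability this preserves $\mu$, and the ideal
becomes contained in the ideal of monomials of weight greater than $\delta$ in the
other coordinates, centered at a point of $W$. Hence
\begin{equation}\label{mult}
\mu\ge\prod(\delta Dw_i)^{n_i-e_i}.
\end{equation}
Some separating basis exists, so $\mu\ge(\delta D)^b$, and all multidegrees of $W$ are
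$O(w_1^n)$ by \eqref{bez1}.

Now let $e$ be the multi-index for which $e_i+\dots+e_m$ is the dimension of the
projection of $W$ to the factors $i,\dots,m$. Then \eqref{mult} holds for this $e$.
This is clear if $m=1$. If $m>1$, there is a transcendence basis of type $e$. The
function field of $W$ has degree at most $\deg_eW<p$ over it, so it is separating.

If $\deg_{e'}W\ne0$, then $\tau_i=\sum_{j\ge i}(e_j-e'_j)\ge0$ for all $i$, and
\[ 1\le\deg_{e'}W=O\Bigl(\prod_iw_i^{e_i-e_i'}\Bigr)
=O\Bigl(\prod_{i\ge2}(w_i/w_{i-1})^{\tau_i}\Bigr). \]
This forces $e'=e$ and $\deg_eW=O(1)$. Therefore $W=\prod W_i$, where $W_i$ has dimension
$e_i$ and finite degree. Choose $i$ with $e_i<n_i$. By \eqref{bez2} and \eqref{mult},
\[ h(W_i)\le\mathcal{W}\cdot\xi^e\xi_i=O\bigl(h(Q)/(Dw_i)\bigr)=o(H/w_i). \]
So $x_i$ lies on a proper subvariety defined over $E_i$, a contradiction.
\end{proof}

A \emph{class} on an abelian variety $B$ is an internal element of
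$\operatorname{NS}(B_\nu)\otimes\R$. A class $V$ has a quadratic canonical height
$\hat h_V$. We write $V\le V'$ if $V'-V$ is nef. The point of the next proposition is
that $V$ and $M$ need not come from line bundles over $\Omega$.

\begin{prop}\label{height}
Let $Z_i$ be a subvariety of an abelian variety $B_i$, both defined over $E_i$. Let
$y_i\in Z_i(\Omega)$ be generic over $E_i$, with $h(y_i)=O(H/w_i)$. Put $Z=\prod Z_i$,
$y=(y_i)$, $L_w=\sum w_i\operatorname{pr}_i^*L$, and assume $n=\dim Z\ge1$. Let $V$ and $M$
be nef classes on $\prod B_i$ such that
\[ V,M\le CL_w,\qquad (V^n-nV^{n-1}M)\cdot Z\ge C^{-1}L_w^n\cdot Z \]
for a real $C>0$. Then $\hat h_V(y)\ge\hat h_M(y)-o(H)$.
\end{prop}

\begin{proof}
We have $\hat h_{L_w}(y)=O(H)$. So we may perturb $V$ and $M$ infinitesimally and assume
that they are ample symmetric $\mathbb{Q}$-line bundles. We may also take $C$ to be an
integer so large that $N=CL_w-V+M$ is ample. A bar denotes the canonical metric, and norms
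of sections are canonical. Put $n_i=\dim Z_i$.

\textit{Step 1.}
We use Siu's inequality for adelic bundles \cite[Theorem 5.2.2]{YZ}. If $\bar L_1$ and
$\bar L_2$ are nef on $Z$ and $\bar L_1^{n+1}>(n+1)\bar L_1^n\bar L_2$, then some multiple
of $\bar L_1-\bar L_2$ has a nonzero section of norm at most $1$ everywhere. By Lemma
\ref{basic}, $\bar L^{n_i+1}\cdot Z_i=o(H/w_i)$. Hence, on $Z$,
\[ \bar V^n\bar M\le C^{n+1}\bar L_w^{n+1}=o(H)L_w^n . \]
For $\bar L_1=\bar V+\eta H\Phi$ and $\bar L_2=\bar M$, where $\Phi$ has degree one on the
base, we get
\[ \bar L_1^{n+1}-(n+1)\bar L_1^n\bar L_2\ge(n+1)\bigl(C^{-1}\eta H-o(H)\bigr)L_w^n, \]
which is positive for a suitable infinitesimal $\eta$. The inequality also applies to
$\bar L_1=\bar N+\eta H\Phi$ and $\bar L_2=0$. Thus, for some internal $D$, there are
nonzero internal sections $f$ of $D(V-M)$ and $f'$ of $DN$ on $Z$ with
\[ \sum_v\log\|f\|_{v,\sup}\le o(DH),\qquad \sum_v\log\|f'\|_{v,\sup}\le o(DH). \]

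\textit{Step 2.}
After a linear change of coordinates over $E_i$, the first $n_i+1$ coordinates
$T_{i,0},\dots,T_{i,n_i}$ define a finite, generically \'etale map
$\pi_i:Z_i\to\PP^{n_i}$. It is \'etale at $y_i$, and $T_{i,0}(y_i)\ne0$. So the affine
coordinates of $\PP^{n_i}$, centered at $\pi_i(y_i)$, give local coordinates $z_i$ at
$y_i$. On $L|_{Z_i}$ we have the canonical metric, the standard metric, and the pull-back of
the standard metric by $\pi_i$. Their logarithms differ by at most $\delta_{i,v}$, where
$\sum_v\delta_{i,v}=o(H/w_i)$.

The norm $Q$ of $ff'$ under $\pi=\prod\pi_i$ is a nonzero form of multidegree
$(\deg\pi)CDw_i$. Its Gauss norm at $v$ is its standard supremum norm, so $h(Q)=o(DH)$.
Moreover $f$ divides $\pi^*Q$ near $y$. By Lemma \ref{roth}, the index $\iota$ of $f$ at $y$
is infinitesimal.

\textit{Step 3.}
Let $z_i'$ be the remaining affine coordinates, centered at $y_i$. Near $y_i$, the variety
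$Z_i$ has equations $z_i'=\Psi_i(z_i,z_i')$. Here $\Psi_i$ is a polynomial map over
$\Omega_{\le H/w_i}$ with no constant term and no term of degree one involving $z_i'$. Let
$R_{i,v}$ be the maximum of $1$ and the absolute values of its coefficients, so that
$\sum_v\log R_{i,v}=O(H/w_i)$. Rescaling $z_i$ by $R_{i,v}^{-2}$ and $z_i'$ by
$R_{i,v}^{-1}$ makes the equations integral. So their solution converges on the open
polydisc $|z_i|_v<R_{i,v}^{-2}$ and satisfies $|z_i'|_v\le1$ there. In particular the
standard norm of $T_{i,0}$ is constant on this polydisc.

Order the monomials by weight and then lexicographically. Let $f_\alpha z^\alpha$ be the
first nonzero term of $f$ at $y$. Its coefficient $f_\alpha$ lies in the fiber of $D(V-M)$
at $y$. Work at a fixed $\nu$ and $v$, and let $\theta>0$. The metric of $\bar N$ is a
uniform limit of roots of metrics given by generating sections. So, for some $l$, there is a
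nonzero section $f''$ of $lDN$ with $\|f''(y)\|_v\ge e^{-l\theta}\|f''\|_{v,\sup}$. The
product $f^lf''$ is a section of $lDCL_w$ with first term $f_\alpha^lf''(y)z^{l\alpha}$.
Divide it by $\prod T_{i,0}^{lDCw_i}$, apply Cauchy's inequality, take $l$-th roots, and let
$\theta\to0$. This gives
\[ \log\|f_\alpha\|_v\le\log\|f\|_{v,\sup}+2DC\sum_iw_i\delta_{i,v}
+2\sum_i|\alpha_i|\log R_{i,v}. \]
Summing over $v$, we find
$-D\hat h_{V-M}(y)\le o(DH)+O(\iota DH)=o(DH)$.
\end{proof}

Call a class $V$ on $B$ \emph{bounded} if $0\le V\le CL$ for some real $C$. For a subvariety
$Z\subset B$ of dimension $n$, let $\rk_ZV$ be the largest $a$ such that
$V^aL^{n-a}\cdot Z$ is not infinitesimal. Put
\[ \rk_Z(V\mid U)=\rk_Z(U+V)-\rk_ZU . \]
Clearly $\rk_ZV\le\rk_ZV'$ if $V\le CV'$ with $C$ real.

\begin{lem}\label{rank}
Let $U$, $V$ and $M$ be bounded classes.
\begin{enumerate}
\item For a homomorphism $\varphi$, we have $\rk_Z\varphi^*V=\rk_{\varphi(Z)}V$. In
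particular $\rk_Z\varphi^*L=\dim\varphi(Z)$.
\item $\rk_Z(M\mid U+V)\le\rk_Z(M\mid U)$.
\item Let $B$ and $Z$ be defined over $\Omega_{<H}$, and let $y\in Z(\Omega)$ be generic over
this field, with $h(y)=O(H)$. If $\rk_Z(M\mid V)=0$ and $\hat h_V(y)=o(H)$, then
$\hat h_M(y)=o(H)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Every subvariety of $Z$ is a component of a proper intersection of $Z$ with
hypersurfaces. So $\rk_ZV$ is the largest dimension of a subvariety $W\subset Z$ for which
$V^{\dim W}\cdot W$ is not infinitesimal. Now use the projection formula, noting that every
subvariety of $\varphi(Z)$ is the image of a subvariety of $Z$ of the same dimension.

(2) By \cite[Theorems 2.25 and 4.6]{BH}, the volume polynomial of nef classes on a projective
variety over an algebraically closed field is Lorentzian, limits of Lorentzian polynomials
are Lorentzian, and the support of a nonzero one is the set of integral bases of a
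polymatroid. Apply this to the standard part of $(t_0L+t_1U+t_2V+t_3M)^n\cdot Z$. For
$I\subset\{1,2,3\}$, the value of $\rk_Z$ on the sum of the corresponding classes is the
maximum of $\sum_{i\in I}\alpha_i$ over the exponents $\alpha$ in the support. This is the
rank function of the polymatroid, so it is submodular.

(3) We may assume $n\ge1$. Put $a=\rk_ZV$ and $V_\eta=V+\eta L$ for real $0<\eta<1$. The
numbers $V^bML^{n-1-b}\cdot Z$ with $b\ge a$ are infinitesimal. So there is a real $C$,
independent of $\eta$, with
\[ V_\eta^n\cdot Z\ge C^{-1}\eta^{n-a},\qquad V_\eta^{n-1}M\cdot Z\le C\eta^{n-a}. \]
Proposition \ref{height} with $m=1$, applied to $V_\eta$ and $M/(2nC^2)$, gives
$\hat h_M(y)\le2nC^2\eta\|y\|^2+o(H)$. Since $\eta$ is arbitrary, (3) follows.
\end{proof}

\begin{prop}\label{vojta}
Write $A=A'\times A''$, where $A'$ and $A''$ are products of some of the $B_\alpha$. Let
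$m>g(g+1)$ and $H>0$. For $1\le i\le m$, let $z_i=(z_i',z_i'')\in X^\circ$ and
$q_i\in\mathcal{Q}$, with $q_i\ge1$, $q_iH\gg s_0$ and $\|z_i\|^2=O(q_iH)$. Assume that, for
$i\ne j$,
\[ \Bigl\|\frac{z_i}{\sqrt{q_i}}-\frac{z_j}{\sqrt{q_j}}\Bigr\|^2=o(H),\qquad
\Hom\bigl(A''^{(1/q_i)},A''^{(1/q_j)}\bigr)=0 . \]
Then $\|z_i''\|^2=o(q_iH)$ for all $i$.
\end{prop}

\begin{proof}
Let $y_i\in X_i\subset A_i$ be the twists of $z_i\in X\subset A$ by $1/q_i$. Then $X_i$ and
$A_i$ are defined over $E=\Omega_{<H}$, and $h(y_i)=O(H)$. The internal real homomorphism
$u_i=\Fr_{q_i}/\sqrt{q_i}$ from $A_i$ to $A$ satisfies $u_i^*L=L$ and
$u_iy_i=z_i/\sqrt{q_i}$.

We compute ranks on the locus over $E$ of a tuple containing all the points under discussion.
By Lemma \ref{rank} (1), the choice of the tuple does not matter. For a linear expression
$\ell$ in these points, $[\ell]$ denotes the pull-back of $L$ by the corresponding map. All
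such classes below are bounded. For $1\in I\subset\{1,\dots,m\}$, put
\[ [y_I]=\sum_{i\in I}[y_i],\qquad V_I=\sum_{i\in I}[u_iy_i-u_1y_1],\qquad
\delta(I)=\rk([y_1]\mid V_I). \]
Each of $[y_I]$ and $[y_1]+V_I$ is at most a real multiple of the other, so
$\delta(I)=\trdeg_EE(y_I)-\rk V_I$. By Lemma \ref{rank} (2), $\delta$ is non-increasing, with
values in $\{0,\dots,g\}$. Hence there is $I$ with $\#I\le g+1$ such that
$\delta(I\cup\{i\})=\delta(I)$ for every $i$.

\textit{Step 1.}
We show that each $y_i$ is algebraic over $E(y_I)$. Put $I'=I\cup\{i\}$. Let $Y\subset X_i$ be
the locus of $y_i$ over the algebraic closure of $E(y_I)$, and suppose that $e=\dim Y>0$. By
the choice of $I$,
\begin{equation}\label{jump}
\rk([u_iy_i-u_1y_1]\mid V_I)=e .
\end{equation}
The variety $Y-y_i$ is not defined over $E$. Otherwise $Y-y$ would be independent of the
generic point $y$ of $Y$, so $Y$ would be a translate of an abelian subvariety, contrary to
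$z_i\in X^\circ$. Therefore we can choose $P\in A_i(\Omega)\setminus A_i(E)$ which is algebraic
over the field generated over $E$ by the Chow point of $Y-y_i$. It is algebraic over
$E(y_{I'})$, so $h(P)=O(H)$.

Let $x_1,\dots,x_N$ be independent generic points of $Y$, in an extension of $\Omega$, and put
$U=\sum_a[x_a-y_i]$. For large $N$, the points $x_a-y_i$ determine the forms of degree
$\deg Y$ vanishing on $Y-y_i$, and hence $Y-y_i$ itself. Thus $\rk([P]\mid U)=0$. We have
\[ [x_a-y_i]\le2[u_ix_a-u_1y_1]+2V_{I'}, \]
and $(y_I,x_a)$ has the same locus as $(y_I,y_i)$. So Lemma \ref{rank} (2) and \eqref{jump}
give
\[ \rk(U+[P]\mid V_{I'})=\rk(U\mid V_{I'})\le\sum_a\rk([u_ix_a-u_1y_1]\mid V_I)=Ne . \]
On the other hand, counting transcendence degrees,
\[ \rk(U\mid V_{I'}+[P])\ge\rk(U\mid[y_{I'}]+[P])=Ne . \]
Subtracting, we get $\rk([P]\mid V_{I'})=0$. By hypothesis the height for $V_{I'}$ is $o(H)$.
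Lemma \ref{rank} (3), applied to the locus of $(y_{I'},P)$, gives $\|P\|^2=o(H)$. This means
that $P\in A_i(E)$, a contradiction.

\textit{Step 2.}
Let $Z$ be the locus of $(y_1'',\dots,y_m'')$ over $E$. By Step 1, $n=\dim Z\le g(g+1)<m$. We
must show that $n=0$, so suppose that $n>0$. Put
\[ L''=\sum_i[y_i''],\qquad M=\frac1m\Bigl[\sum_iu_iy_i''\Bigr],\qquad
V=L''-M=\frac1m\sum_{i<j}[u_iy_i''-u_jy_j''] . \]
Let $C\subset Z$ be a curve, with normalization $\tilde C$. The mixed terms of $M$ are real
combinations of pull-backs of Poincar\'e classes by $\mathrm{id}\times\psi$, with
$\psi\in\Hom^*(A_j'',A_i''^\vee)$ and $i\ne j$. Up to sign, the degree of such a class on $C$ is
the trace of the composite of $\psi$ with
$A_i''^\vee\to\operatorname{Jac}(\tilde C)\to A_j''$. The last map is a homomorphism over
$\Omega$, so it vanishes. Hence $M\cdot C=L''\cdot C/m$. As $V$ and $M$ are nef, on $Z$ we have
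\[ V^n\ge L''^n-nL''^{n-1}M=(1-n/m)L''^n . \]
So $\rk V=n$ and $\rk(L''\mid V)=0$. By Lemma \ref{rank} (3), all $y_i''$ are rational over $E$,
which contradicts $n>0$.
\end{proof}

\subsection{Proof of Theorem \ref{large}}

(1) Let $H_0=\min_j\|z_j\|^2$, and write $\|z_j\|^2=q_jh_j$ with $q_j\in\mathcal{Q}$ and
$H_0\le h_j<pH_0$. By Lemma \ref{shrink} (3), we may assume that all numbers
$|\log(h_i/h_j)|/\log p$ are infinitesimal, and that the vectors $z_j/\|z_j\|$ are
infinitesimally near each other. By Lemma \ref{shrink} (2), it suffices to exclude that $(h_j)$
is spread.

If it is, choose $m=g+1$ indices, called $1,\dots,m$, with $h_1\ll\dots\ll h_m$. Put $H=h_m$ and
$w_i=\lceil H/h_i\rceil$, so that \eqref{weights} holds. Define $y_i\in X_i\subset A_i$ and $u_i$
as in the last proof. Then $\|y_i\|^2=h_i$, and $X_i$ and $A_i$ are defined over
$E_i=\Omega_{<h_i}$. The locus $Z_i\subset X_i$ of $y_i$ over $E_i$ has dimension $n_i>0$. It has
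finite stabilizer, because $z_i\in X^\circ$. Put $Z=\prod Z_i$, $n=\dim Z$ and
\[ V=\sum_{i<m}\bigl(\sqrt{w_i}\,u_i\operatorname{pr}_i-u_m\operatorname{pr}_m\bigr)^*L . \]
Then $V\le2mL_w$ and $\hat h_V(y)=o(H)$.

The map $\Delta:(x_i)\mapsto(x_i-x_m)_{i<m}$ is generically finite on
$Z'=\prod Z_i^{(q_i)}\subset A^m$. Indeed, if $a\in A$ stabilizes no factor of $Z'$, then
$Z'\cap(Z'-(a,\dots,a))$ has dimension at most $n-m$, and these sets cannot cover an open subset
of $Z'$ because $g<m$. Next, $\Fr_{q_i}$ has degree $q_i^{n_i}$ on $Z_i$. Multiplying the $i$-th
variable by $\lambda$ multiplies intersection numbers with $Z'$ by $\lambda^{2n_i}$; this holds
for integers $\lambda$, and hence for real $\lambda$. Therefore
\[ V^n\cdot Z=\prod w_i^{n_i}\cdot\bigl((\Delta^*L)^n\cdot Z'\bigr)\ge\prod w_i^{n_i}
\asymp L_w^n\cdot Z . \]
So Proposition \ref{height} applies with $M=\eta L_w$ for a small real $\eta>0$. It gives
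$\eta H\le o(H)$, which is absurd.

(2) Write $B_{\alpha,j}=B_\alpha^{(1/q_j)}$. After shrinking $J$ at most $g$ times, every $\alpha$
is of one of two kinds. Either the $B_{\alpha,j}$ with $j\in J$ are all isogenous over $\Omega$, or
this holds on no large subset of $J$. Let $A'$ and $A''$ be the products of the factors of the first
and second kind, and write $z_j=(z_j',z_j'')$.

We first treat $z_j''$. By Lemma \ref{shrink}, we may assume that the vectors $z_j/\sqrt{q_jH}$ are
infinitesimally near each other, and that $\|z_j''\|^2=o(q_jH)$ holds either for all $j$ or for none.
Fix an abelian variety $B$ and an index $\alpha$ of the second kind. Let $C_j\in[0,\infty]$ be the
infimum of the $C$ such that $\psi^*L\le CL$ for some internal isogeny $\psi:B\to B_{\alpha,j}$. By
Lemma \ref{shrink} (1), any large subset of $J$ has a large subset on which $C_j$ is infinite, that
is, on which $B_{\alpha,j}$ is not isogenous to $B$. Using this repeatedly, we can choose any finite
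number of indices such that the corresponding twists of $A''$ have pairwise no common isogeny factor.
By Proposition \ref{vojta}, $\|z_j''\|^2=o(q_jH)$ for these indices, and hence for all $j$.

Since $(q_j)$ is spread, Corollary \ref{twist} shows that $A'\subset A_0$. Let $B$ be one of the twists
$A'^{(1/q_j)}$. Choose a family of isogenies $\psi_j\in\Hom(B,A'^{(1/q_j)})$ and points
$\gamma_j\in B(\Omega)$ with $\Fr_{q_j}\psi_j(\gamma_j)=z_j'$. Then $\|\gamma_j\|^2=O(H)$. If $\Lambda$
witnesses that $(z_j)$ is thin, then $\gamma_j$ is at distance $o(\sqrt H)$ from the span of
$\Hom^*(A,B)\Lambda$, which has dimension $O(1+r)$. By Lemma \ref{shrink} (3), we may assume that
$\|\gamma_j-\gamma\|^2=o(H)$ for a fixed $\gamma\in B(\Omega)$. The points
$b_j=\psi_j^{(q_j)}(\gamma^{(q_j)})$ form a Frobenius family, and
\[ \|z_j'-b_j\|^2=q_j\|\psi_j(\gamma_j-\gamma)\|^2=o(q_jH). \]
This proves Theorem \ref{large}. \qed

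\section{Proof of the main theorems}

A Frobenius family $Y_j=\varphi_j(Y^{(q_j)})$ is \emph{normalized} if every $\varphi_j$ has finite
kernel and $h(Y)=O(h(Y'))$ for every translate $Y'$ of $Y$ in $B$. Its \emph{size} at $j$ is
$t_j=q_jh(Y)$. Thus $Y_j\subset A_0$ is defined over $\Omega_{\le t_j}$.

\begin{lem}\label{normal}
Let $(Y_j)$ be a Frobenius family indexed by a large set $J$.
\begin{enumerate}
\item After shrinking $J$, it can be presented with the same exponents and with all $\varphi_j$ of
finite kernel. It is then the translate of a normalized family by a thin family.
\item If it is normalized and $t_j\gg s_0$, then no translate of $Y_j$ in $A$ is defined over
$\Omega_{<t_j}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The reduced identity components of the kernels of $\varphi_j^{(1/q_j)}$ are abelian subvarieties
of $B$ whose degrees have a real bound. There are only finitely many of these. So we may assume that
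they are all equal, and divide $B$ by them. The second assertion follows from Lemma \ref{minimal},
because a Frobenius family of points is thin.

(2) Otherwise some translate of $Y_j$ through $0$ is defined over $\Omega_{<t_j}$. The components of its
inverse image under $\varphi_j$ are translates of $Y^{(q_j)}$ defined over this field. So a translate of
$Y$ has height $o(h(Y))$, a contradiction.
\end{proof}

\begin{prop}\label{core}
In the situation of \S\ref{setting}, let $J$ be large and let $(x_j)_{j\in J}$ be a thin family in $X$,
every infinite subfamily of which is dense in $X$. Then $X$ is $\Omega_{<s_0}$-special.
\end{prop}

\begin{proof}
Discarding finitely many indices, we may assume that $x_j\in X^\circ$. Consider inclusions
\begin{equation}\label{decomp}
x_j\in W_j=a_j+Y_{1,j}+\dots+Y_{\ell,j}\subset X,
\end{equation}
valid for all $j$ in a large subset of $J$. Here $(a_j)$ is thin, and
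$Y_{l,j}=\varphi_{l,j}(Y_l^{(q_{l,j})})$ is a normalized Frobenius family of dimension $e_l>0$. For
example, we may take $\ell=0$ and $a_j=x_j$.

Since $x_j\in X^\circ$, every partial sum of the $Y_{l,j}$ has finite stabilizer. If $Y$ and $Y'$ are
subvarieties with $\dim(Y+Y')=\dim Y$, then $Y'-Y'$ stabilizes $Y$. So adding a summand always raises the
dimension, and $\ell\le g$. We may therefore choose \eqref{decomp} so that
\[ \textstyle\sum_l3^{e_l} \]
is maximal, and shrink $J$ accordingly. Maximality persists under further shrinking.

\textit{Step 1.}
If $l\ne l'$ and $q_{l,j}/q_{l',j}$ is constant on a large set, then $Y_{l,j}+Y_{l',j}$ is a Frobenius
family there, of dimension greater than $e_l$ and $e_{l'}$. By Lemma \ref{normal} (1), this contradicts
maximality. So we may assume that these ratios are spread. A spread family has at most one member
comparable with a given number. Hence, after shrinking and renumbering, the sizes $t_{l,j}$ satisfy
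$t_{l,j}\ll t_{1,j}$ for $l>1$. Put $t_j=t_{1,j}$, or $t_j=0$ if $\ell=0$. For the same reason we may
assume that either $t_j\ll s_0$ for all $j$, or $t_j\gg s_0$ for all $j$. Put
\[ s_j=\max\{t_j,\|a_j\|^2\}. \]
By Lemma \ref{shrink} (1), we may assume that either $s_j=O(s_0)$ for all $j$, or $s_j\gg s_0$ for all
$j$.

Suppose that $s_j=O(s_0)$. Then $t_j\ll s_0$. By Lemma \ref{shrink} (3), we may assume that
$\|a_j-a\|^2=o(s_0)$ for a fixed $a\in A(\Omega_{\le s_0})$. By Lemma \ref{basic} (2), applied to the
$Y_l$, the points with $\|x\|^2=o(s_0)$ are dense in each $W_j-a$. So they are dense in $X-a$, and
Corollary \ref{small} gives the conclusion. It remains to show that $s_j\gg s_0$ is impossible.

\textit{Step 2.}
Assume that $s_j\gg s_0$. For points $y_l\in Y_l$ of height $O(h(Y_l))$, put
\[ c_{l,j}=\varphi_{l,j}\bigl(y_l^{(q_{l,j})}\bigr),\qquad z_j=a_j+\sum_lc_{l,j}\in W_j . \]
Then $\|c_{l,j}\|^2=O(t_{l,j})$, and $(z_j)$ is thin. For each $j$, the condition $z_j\in X^\circ$ defines a
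nonempty internal open subset of $\prod Y_l$. As $J$ is internally finite, Lemma \ref{basic} (2) lets us
choose the $y_l$ so that $z_j\in X^\circ$ for all $j$.

After shrinking, one of the following holds for all $j$:
\[ \text{(i) } s_j\asymp t_j,\qquad\qquad\text{(ii) } s_j\gg t_j . \]
We claim that, after shrinking, $s_j\asymp q_jH$ for some $H>0$ and a spread family $q_j\ge1$ in
$\mathcal{Q}$. In case (i), take $q_j=q_{1,j}$ and $H=h(Y_1)$. In case (ii) we have
$\|z_j\|^2\asymp\|a_j\|^2=s_j$, so Theorem \ref{large} (1) provides $q_j$ and $H$. We may assume that $(q_j)$
is spread or constant. If it is constant, then $s_j\asymp s$ for a fixed $s\gg s_0$, and we may assume that
$\|a_j-a\|^2=o(s)$, where $a$ is one of the $a_j$. Then every $W_j-a$ is defined over $\Omega_{<s}$, and hence
so is $X-a$. As $X$ is defined over this field and has finite stabilizer, $a$ is rational over
$\Omega_{<s}$. This contradicts $\|a\|^2\asymp s$, and the claim follows.

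\textit{Step 3.}
By Theorem \ref{large} (2), we may assume that $z_j-b_j$ is rational over $\Omega_{<s_j}$, where $(b_j)$ is a
Frobenius family of points with exponents $(q_j)$. Put
\begin{align*}
T_j&=b_j+Y_{1,j}-c_{1,j},&U_j&=\textstyle\sum_{l>1}Y_{l,j},&
a_j'&=z_j-b_j-\textstyle\sum_{l>1}c_{l,j}&&\text{in case (i),}\\
T_j&=\{b_j\},&U_j&=\textstyle\sum_{l}Y_{l,j},&
a_j'&=z_j-b_j-\textstyle\sum_{l}c_{l,j}&&\text{in case (ii).}
\end{align*}
In both cases $W_j=a_j'+T_j+U_j$, the family $(a_j')$ is thin, and $a_j'$ and $U_j$ are defined over
$\Omega_{<s_j}$. But $T_j$ is not defined over $\Omega_{<s_j}$. In case (i) this is Lemma \ref{normal} (2), and
in case (ii) it follows from $\|z_j\|^2\asymp s_j$.

Now $(T_j)$ is a Frobenius family with exponents $(q_j)$. By Lemma \ref{normal} (1), we may write
$T_j=\varphi_j(T^{(q_j)})$, where $T\subset B$ and each $\varphi_j$ has finite kernel. Then $T$ is not defined
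over $\Omega_{<H}$. Let $\tilde T$ be the smallest closed subset of $B$ which is defined over $\Omega_{<H}$ and
contains $T$. It is irreducible, and $\dim\tilde T>\dim T$. For each $j$, the set
\[ \bigl\{y\in B\bigm| a_j'+\varphi_j(y^{(q_j)})+U_j\subset X\bigr\} \]
is the twist by $1/q_j$ of a closed set defined over $\Omega_{<s_j}$. So it is closed and defined over
$\Omega_{<H}$. It contains $T$, and hence $\tilde T$. Thus
\[ x_j\in a_j'+\varphi_j\bigl(\tilde T^{(q_j)}\bigr)+U_j\subset X . \]
After normalizing the new summand, this has the form \eqref{decomp} with a larger value of $\sum3^{e_l}$. This
contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As in \cite{GGK}, we first bound the degree of $A$. Translate $X$ by one of its points so that $0\in X$, and
adjoin this point to $\Gamma$. Replace $A$ by the abelian subvariety generated by $X$, and $\Gamma$ by the
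division group of its orthogonal projection to this subvariety. The rank grows by at most one, and the set in the
theorem does not become smaller. Now $A$ is the sum of $g$ copies of $X$. The pull-back of $L$ by addition is at
most $2(\operatorname{pr}_1^*L+\operatorname{pr}_2^*L)$, so the degree of a sum of subvarieties is bounded in terms
of $g$ and their degrees. Thus $\deg_LA$ is bounded in terms of $g$ and $d$. Using $3L$, we embed $A$ in a
projective space of bounded dimension, so that $A$, $X$ and the graph of the group law have bounded degree.

Suppose that the theorem fails. For each $\nu$ take a counterexample of this kind to $c=\nu$, $\epsilon=1/\nu$,
and form the ultraproduct. We obtain $X\subset A$ over $\Omega$, not $\Omega_0$-special, an internal group $\Gamma$
of rank $r$, and an internal set $S\subset X(\Omega)$ of points at distance $o(R(X))$ from $\Gamma$. By B\'ezout's
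theorem, for no real $C$ is $S$ covered by $C^{1+r}$ hypersurfaces of degree at most $C$ not containing $X$.

Let $N_b$ be the dimension of the space of forms of degree $b$ modulo those vanishing on $X$. For a positive
integer $C$, we can choose $C^{1+r}$ points of $S$ such that, for each $b\le C$, any $N_b$ of them impose
independent conditions on forms of degree $b$. Indeed, for each $b$ and each set of fewer than $N_b$ earlier
points, the next point has to avoid one hypersurface of degree $b$ through that set, not containing $X$. This
makes at most $C_1^{1+r}$ hypersurfaces, with $C_1$ real. By overspill the choice is possible for an infinite $C$.
We get a family $(x_j)_{j\in J}$ in $S$, with $J$ large, every infinite subfamily of which is dense in $X$.

By \eqref{special} and Lemma \ref{minimal}, there is $s_0>0$ such that $(\bar A,\bar X)$ descends to
$\Omega_{\le s_0}$ but not to $\Omega_{<s_0}$. Choose an equivalent pair $(A^\flat,X^\flat)$ over
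$\Omega_{\le s_0}$, with $A^\flat$ a product as in \S\ref{setting}. After multiplying $X^\flat$ by an integer, it is
the image of $X$ under a homomorphism followed by a translation. The pair $(A,X)$ is equivalent to
$(G\times A^\flat,G\times X^\flat)$, and torsion points are dense in each $G_\nu$. So Lemma \ref{basic} gives
$R(X)^2=O(s_0)$. Hence the image of $(x_j)$ in $X^\flat$ is thin, and its infinite subfamilies are still dense. By
Proposition \ref{core} and \eqref{special}, $(A^\flat,X^\flat)$ descends to $\Omega_{<s_0}$. This contradicts the
choice of $s_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ML}]
We may assume that the line bundle is symmetric and very ample, and that $X$ is not $\Fp$-special. Since $\Gamma$
has finite rank, we may also assume that $F$ has a finite transcendence basis $\tau_1,\dots,\tau_n$ over $\Fp$. Let
$k$ be an algebraic closure of $\Fp(a,b)$, where $a$ and $b$ are $n$-tuples of indeterminates. Embed $F$ in
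$K=\overline{k(t)}$ by $\tau_i\mapsto a_i+b_it$.

We have $F\cap k=\Fp$. Otherwise, some transcendental $\beta\in k$ satisfies a nontrivial relation
$Q(\beta,a+bt)=0$ over $\Fp$. Setting $t=0$ and $t=1$, we find that $a$ and $a+b$ lie on a hypersurface defined over
$\Fp(\beta)$. This gives $\trdeg\Fp(a,b)\le2n-1$, which is absurd.

By \eqref{special} and Lemma \ref{minimal}, $X_K$ is not $k$-special. By Theorem \ref{main}, $X(F)\cap\Gamma$ lies on
$c^{1+r}$ hypersurfaces over $K$ of degree at most $c$, none containing $X$. Expand their equations in a basis of $K$
over $F$, and keep for each one a component which does not vanish on $X$. Thus we may assume that the hypersurfaces are
defined over $F$. The components of their intersections with $X$ have smaller dimension, and their number and degrees
are controlled by B\'ezout's theorem. Since points are special, the theorem follows by induction on $\dim X$.
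\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
In (1), the special subvarieties are exactly the translates of abelian subvarieties. In (2), $C$ has degree $g$ with
respect to the theta divisor. If $C$ were special, it would be dominated by a curve over $\Fp$, and hence separably
dominated by a Frobenius twist of that curve. By the theorem of de Franchis, a curve has only finitely many separable
quotients of genus at least $2$, so $C$ would be defined over $\Fp$. Hence the only special subvarieties of $C$ are its
points.
\end{proof}

\end{document}
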